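# Trees contain nearly linear ladders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shelah showed that a binary relation encodes arbitrarily tall trees if and only if it encodes arbitrarily long orders. In 1981 Hodges showed that a tree of height about $2^{k+1}$ yields an order of length $k$. We prove that height $O(k\log^2k)$ suffices and that height $\Omega(k\log\log k)$ is necessary. It follows that a class of Littlestone dimension $\ell$ has dual Littlestone dimension $O(\ell^22^\ell)$, where the base 2 is optimal. For real-valued functions, the required height is exponential if the scale may shrink only by a factor in $[2,3)$. It is quasi-polynomial for a factor of at least 5, and it is not polynomial for any fixed factor.

## 1. Introduction

Logarithms are to base 2. Let $E:X\times Y\to\{0,1\}$. We call the elements of $X$ *points* and the elements of $Y$ *hypotheses*. For binary strings, $\preceq$ is the prefix order and $\sigma\wedge\tau$ is the longest common prefix.

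A *$t$-tree* consists of points $x_\sigma$ for $\sigma\in\{0,1\}^{<t}$ and hypotheses $y_\eta$ for $\eta\in\{0,1\}^t$, such that $E(x_\sigma,y_\eta)=b$ whenever $\sigma b\preceq\eta$. The largest such $t$ is the *Littlestone dimension*, or Shelah 2-rank.

A *$k$-ladder* consists of $x_1,\dots,x_k$ and $y_1,\dots,y_k$ such that $E(x_p,y_q)=1$ exactly when $p\le q$. The largest such $k$ is the *threshold dimension*.

Shelah [Sh] proved that these two dimensions are finite together. Hodges [Ho] proved that a $2^t$-ladder yields a $t$-tree, and that a $(2^{k+1}-2)$-tree yields a $k$-ladder. The first exponential is necessary, as linear orders show. We remove the second.

Let $H(k)$ be the largest Littlestone dimension of a relation of threshold dimension at most $k$. The class of all subsets of $k$ points, together with Hodges' theorem, gives
$$k\le H(k)<2^{k+2}.$$
To my knowledge no subexponential upper bound was known. Hodges' bound is the one quoted in the recent papers [CT, HL].

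**Theorem 1.** There are absolute constants $c,C>0$ such that, for all large $k$,
$$c\,k\log\log k\le H(k)\le C\,k\log^2k.$$

**Corollary 2.** Let $k,\ell\ge2$.

1. If a relation has Littlestone dimension $\ell$, its transpose has Littlestone dimension $O(\ell^22^\ell)$.
2. For sufficiently small $\varepsilon$, every sufficiently large graph with no $k$-ladder has a stable regular equipartition, in the sense of [MS, CJ], with $\varepsilon^{-O(k\log^2k)}$ parts.
3. Every $n$-vertex graph with no $k$-ladder has a clique or independent set of size at least $\frac12n^{\Omega(1/(k\log^2k))}-1$.
4. In the realizable setting, a class of threshold dimension $k$ can be learned online with $O(k\log^2k)$ mistakes. For fixed accuracy, confidence and approximate-privacy parameters, it can be privately PAC learned from $O(k\log^3k)$ examples.

*Proof.* In (1), the threshold dimension is less than $2^{\ell+1}$ and is invariant under transposition. Apply Theorem 1. For the other parts, substitute Theorem 1 into the following bounds in terms of the Littlestone dimension $\ell$:

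- $(1+o(1))\varepsilon^{-\ell-1}$ parts [CJ];
- a clique or independent set of size $\frac12n^{1/(\ell+1)}-1$ [Bh];
- $\ell$ mistakes [Li] and $O(\ell\log\ell)$ examples [MY]. ∎

The best previous bound in (1) was $\frac32\cdot9^\ell$, in the paper of Hatami and Lalov [HL]. They also note the lower bound $2^\ell$, so (1) determines the base of the exponential. In (2)–(4), Hodges' theorem gives $2^{O(k)}$ in place of the nearly linear functions of $k$.

### Real-valued functions

Let $f:X\times Y\to[0,1]$. We use the definitions of Conant and Terry [CT].

- A *$(t,\delta)$-tree* has values $r_\sigma\in[0,1]$ such that $f(x_\sigma,y_\eta)\le r_\sigma$ if $\sigma0\preceq\eta$, and $f(x_\sigma,y_\eta)\ge r_\sigma+\delta$ if $\sigma1\preceq\eta$.
- A *$(k,\delta)$-ladder* has values $r_p\in[0,1]$ such that $f(x_p,y_q)\le r_p$ if $p>q$, and $f(x_p,y_q)\ge r_p+\delta$ if $p\le q$.

Let $T_\rho(k)$ be the least $t$ such that, for all $f$ and $\delta$, a $(t,\rho\delta)$-tree forces a $(k,\delta)$-ladder. Conant and Terry proved that $T_2(k)\le\binom{2k}k-1$, and that $T_\rho(k)=\infty$ for $\rho<2$ and $k\ge3$.

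**Theorem 3.** Fix an integer $j\ge1$ and let $k\to\infty$.

- (a) If $2\le\rho<3$, then $T_\rho(k)=2^{\Theta(k)}$.
- (b) If $\rho\ge6j-1$, then $\log T_\rho(k)=O_j\big((\log k)^{1+1/j}\big)$. In particular, $T_5(k)\le k^{O(\log k)}$.
- (c) If $\rho<2j+2$, then $\log T_\rho(k)=\Omega_j\big((\log k)^{1+1/(j+2)}\big)$.

Sections 2 and 3 prove the upper bound in Theorem 1, using only the Sauer–Shelah lemma. Section 4 proves the lower bound. Sections 5 and 6 prove Theorem 3.

## 2. Preliminaries

We use the Sauer–Shelah lemma in the following form. A family of patterns on $n$ points that shatters no set of more than $d$ points has at most $\sum_{i\le d}\binom ni\le(n+1)^d$ members.

### Chains

A *chain of length $n$* is a sequence $y_0,x_1,y_1,\dots,x_n,y_n$ such that $E(x_p,y_q)=1$ exactly when $p\le q$. Write $\operatorname{ch}(X',Y')$ for the greatest length of a chain with points in $X'$ and hypotheses in $Y'$.

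A chain of length $n$ contains an $n$-ladder, and an $(n+1)$-ladder contains a chain of length $n$. A shattered set of $n$ points gives a chain of length $n$. Any subset of the points of a chain defines a *subchain*: keep $y_0$ and the corresponding pairs $x_p,y_p$.

**Lemma 4 (gluing).** Let $\mathcal A,\mathcal A'$ be chains of lengths $a,a'$. Suppose the points of $\mathcal A$ have value 1 on all hypotheses of $\mathcal A'$, and the points of $\mathcal A'$ have value 0 on all hypotheses of $\mathcal A$. Then there is a chain of length $a+a'$.

If in addition a point $x$ has value 0 on the hypotheses of $\mathcal A$ and value 1 on those of $\mathcal A'$, there is a chain of length $a+a'+1$.

*Proof.* For the first claim, list $\mathcal A$ and then $\mathcal A'$ without its first hypothesis. For the second, list $\mathcal A,x,\mathcal A'$. ∎

### Decision trees

A decision tree queries points and routes a hypothesis $y$ according to the values $E(x,y)$. It *separates* a set of hypotheses if they reach distinct leaves.

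Let $\pi_t(X,Y)$ be the largest size of a subset of $Y$ separated by a tree of depth at most $t$ with queries in $X$. This is the thicket shatter function of [Bh]. Always $\pi_t\le2^t$, with equality if there is a $t$-tree.

When a tree separating $Y$ is fixed, let $P(y)$ be the set of at most $t$ points queried on input $y$. Put $P(B)=\bigcup_{y\in B}P(y)$. Pruning the tree shows that $\pi_t(P(B),B)=|B|$ for every $B\subseteq Y$.

**Lemma 5.**

- (a) If a tree of depth at most $t$ separates $Y$ and $|Y|\ge2$, then one of its queries takes each value on at least $|Y|/(2t)$ members of $Y$.
- (b) $\pi_t(X_0\cup X_1,Y)\le\pi_t(X_0,Y)\,\pi_t(X_1,Y)$.

*Proof.* (a) Walk down from the root, always entering a child that receives at least as many hypotheses as its sibling. In at most $t$ steps we discard $|Y|-1\ge|Y|/2$ hypotheses. Take a step that discards the most.

(b) Induct on $t$. The claim is trivial if an optimal tree makes no query. Otherwise, assume by symmetry that its first query lies in $X_0$ and splits $Y$ into $Y_0,Y_1$. Then
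$$\pi_t(X_0\cup X_1,Y)\le\sum_{b=0,1}\pi_{t-1}(X_0,Y_b)\,\pi_{t-1}(X_1,Y_b)\le\pi_t(X_0,Y)\,\pi_t(X_1,Y).\qquad∎$$

Part (b) is a counting version of the subadditivity of Littlestone dimension; see [HL]. The next lemma is the standard sampling argument behind Dudley's packing bound [Du].

**Lemma 6.** Let $|Y|\le2^t$, let $\nu$ be a probability measure on $Y$, and let $\sim_z$ be a relation on $Y$ for each $z\in Y$. Let $1/\varepsilon$ be a positive integer and put $m=2t/\varepsilon$. Then there are $z_1,\dots,z_m$ such that, for all $y,y'\in Y$,
$$y\sim_{z_i}y'\text{ for all }i\quad\Longrightarrow\quad\nu\{z:y\not\sim_zy'\}\le\varepsilon.$$

*Proof.* Sample the $z_i$ independently from $\nu$. The probability that some pair violates the implication is at most $4^t(1-\varepsilon)^m\le4^te^{-2t}<1$. ∎

## 3. The nearly linear upper bound

Put $\psi(0)=0$ and $\psi(n)=n\log(2n)$ for $n\ge1$.

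**Theorem 7.** For $t\ge16$ and every finite relation with $Y\ne\emptyset$,
$$\log\pi_t(X,Y)\le20000\,\psi(\operatorname{ch}(X,Y))\log t.$$

Apply this to a $t$-tree in a relation of threshold dimension at most $k$. We get $t/\log t\le20000\,k\log(2k)$, so $t=O(k\log^2k)$. This is the upper bound in Theorem 1.

The proof studies an extremal relation. We find an almost longest chain, together with large sets of hypotheses whose chains can be glued to its subchains. Convexity of $\psi$ forces these hypotheses to be almost constant on the points of the chain. They therefore have few patterns on it, which leaves enough freedom to extend the chain beyond the maximum length.

### Setup

Fix $t\ge16$ and put $L=\log t$. Let $K$ be the maximum of
$$\frac{\log\pi_t(X,Y)}{\psi(\operatorname{ch}(X,Y))}$$
over all finite relations with $\operatorname{ch}(X,Y)\ge1$. The maximum exists because $\pi_t$ is an integer at most $2^t$ and $\psi(n)\to\infty$. If $\operatorname{ch}(X,Y)=0$, every point is constant on $Y$ and $\pi_t=1$. Thus every finite relation with $Y'\neq\emptyset$ satisfies
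$$\log\pi_t(X',Y')\le K\psi(\operatorname{ch}(X',Y')).\tag{1}$$

Suppose for a contradiction that $K>20000L$. Take a relation attaining $K$, and let $k$ be its greatest chain length. Replace $Y$ by a largest separated subset and fix a tree of depth at most $t$ separating it. Then
$$\log|Y|=K\psi(k),\qquad\operatorname{ch}(X,Y)\le k,\qquad1\le k\le t.$$

Call $B\subseteq Y$ *$\lambda$-large* if $|B|\ge2^{-\lambda}|Y|$. Let $d(\lambda)$ be the largest size of a set $Q\subseteq X$ on which each of the $2^{|Q|}$ patterns is taken by a $\lambda$-large set of hypotheses. Note that $d(\lambda)\le k$.

Let $\ell$ be the least integer $\ell\ge\lceil800L\rceil$ such that
$$d(\lambda)\le\frac{\lambda}{16L}\quad\text{for every integer }\lambda>\ell.$$
By minimality,
$$\ell=\lceil800L\rceil\qquad\text{or}\qquad d(\ell)>\frac{\ell}{16L}.\tag{2}$$
Put $\mu=4\ell/K$.

### Step 1: few patterns cover almost all hypotheses

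A set of points partitions $Y$ into *cells* of hypotheses that agree on it.

**Claim 1.** For any set of at most $8t^3$ points, some collection of at most $2^\ell$ cells covers all but at most $2^{-2\ell}|Y|$ hypotheses.

*Proof.* The patterns of the $\lambda$-large cells shatter no set of more than $d(\lambda)$ points. So for an integer $\lambda>\ell$, the number of these cells is at most
$$(8t^3+1)^{d(\lambda)}\le t^{4d(\lambda)}\le2^{\lambda/4}.$$
Take the $4\ell$-large cells, of which there are at most $2^\ell$. Every other cell has relative size in $[2^{-\lambda},2^{1-\lambda})$ for some integer $\lambda>4\ell$. The total relative size of these other cells is at most
$$\sum_{\lambda>4\ell}2^{\lambda/4}2^{1-\lambda}\le3\cdot2^{-3\ell}\le2^{-2\ell}.\qquad∎$$

### Step 2: decoupling

Say that $B\subseteq Y$ is *decoupled* from a chain $\mathcal A$ if both of the following hold:

- each point of $\mathcal A$ is constant on $B$;
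- each point of $P(B)$ is constant on the hypotheses of $\mathcal A$.

**Claim 2.** Let $U$ be $\ell$-large. Let $\nu$ be a probability measure on $Y$ with $\nu(z)\le2^\ell/|Y|$ for all $z$. Then there are:

- a chain $\mathcal A$ with hypotheses in $U$, of length $k-g$, where $0\le g\log(2k)\le\mu$;
- a family $\mathcal B$ of $4\ell$-large subsets of the support of $\nu$, each decoupled from $\mathcal A$, with $\nu(\bigcup\mathcal B)\ge1/2$.

Distinct members of $\mathcal B$ have distinct patterns on the points of $\mathcal A$.

*Proof.* Apply Lemma 6 with $\varepsilon=1/(4k)$, where $y\sim_zy'$ means that $y$ and $y'$ agree on $P(z)$. The sets $P(z_i)$ contain at most $8kt^2\le8t^3$ points in total. By Claim 1, some cell of these points meets $U$ in a set $A$ with
$$|A|\ge2^{-\ell}(2^{-\ell}-2^{-2\ell})|Y|\ge2^{-4\ell}|Y|.$$
Let $\mathcal A$ be a longest chain in $(X,A)$, and write its length as $k-g$. By (1),
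$$\psi(k)-\mu\le\psi(k-g)\le(k-g)\log(2k).$$
Hence $g\log(2k)\le\mu$.

Let $Z$ consist of those $z$ in the support of $\nu$ for which all hypotheses of $\mathcal A$ agree on $P(z)$. Compare the first hypothesis of $\mathcal A$ with each of the at most $k$ others. The choice of the $z_i$ gives $\nu(Z)\ge1-k\varepsilon=3/4$.

Partition $Z$ by the pattern on the points of $\mathcal A$, and let $\mathcal B$ consist of the $4\ell$-large parts. Each part is decoupled from $\mathcal A$. By Claim 1, the discarded parts have total size at most $(2^{-2\ell}+2^\ell2^{-4\ell})|Y|$. Their $\nu$-measure is therefore at most $2^{-\ell}+2^{-2\ell}\le1/4$. ∎

### Step 3: decoupled hypotheses are almost constant on the chain

Take $\mathcal A$ and $\mathcal B$ from Claim 2, and let $B\in\mathcal B$. For $i=0,1$, define:

- $a_i$, the number of points of $\mathcal A$ with value $i$ on $B$, so that $a_0+a_1=k-g$;
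- $X_i$, the set of points of $P(B)$ with value $i$ on the hypotheses of $\mathcal A$;
- $b_i=\operatorname{ch}(X_i,B)$.

By Lemma 4, the subchain of $\mathcal A$ counted by $a_1$ can be placed before any chain in $(X_0,B)$. The subchain counted by $a_0$ can be placed after any chain in $(X_1,B)$. Thus
$$a_1+b_0\le k,\qquad a_0+b_1\le k.\tag{3}$$
Since $P(B)=X_0\cup X_1$, Lemma 5(b) gives $|B|\le\pi_t(X_0,B)\pi_t(X_1,B)$. As $B$ is $4\ell$-large, (1) yields
$$\psi(b_0)+\psi(b_1)\ge\psi(k)-\mu.\tag{4}$$

**Claim 3.** For every $B\in\mathcal B$, we have $\min(a_0,a_1)\le4\mu$. Moreover, $|\mathcal B|\le2^{10\mu+1}$.

*Proof.* Let $a=\min(a_0,a_1)\le k/2$, and suppose $a>0$. By (3), (4) and monotonicity of $\psi$,
$$\psi(k)-\mu\le\psi(k-a)+\psi(a+g)\le\psi(k)+g\log(2k)-(a+g)\log\frac{k}{a+g}.$$
So $(a+g)\log\frac k{a+g}\le2\mu$. Since $a+g\le k$ and $g\le\mu$,
$$a\log\frac ka=a\log\frac{k}{a+g}+a\log\Big(1+\frac ga\Big)\le2\mu+g\log e\le4\mu.$$
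In particular $a\le4\mu$, because $k/a\ge2$. Also
$$\sum_{i\le a}\binom ki\le(ek/a)^a\le2^{10\mu}.$$
The bounds $a\le4\mu$ and $\sum_{i\le a}\binom ki\le2^{10\mu}$ also hold when $a=0$.

A pattern is determined by its majority value and its set of minority positions. Applying the last bound to the largest $a$ that occurs gives $|\mathcal B|\le2\cdot2^{10\mu}$. ∎

### Step 4: the contradiction

We treat the two alternatives in (2).

**Case 1: $\ell=\lceil800L\rceil$.** Here $\mu<1/4$. By Lemma 5(a), some point $x$ splits $Y$ into $\ell$-large sets $Y_0,Y_1$, on which it has values 0 and 1. Apply Claim 2 with $U=Y_0$ and $\nu$ uniform on $Y_1$, and take any $B\in\mathcal B$.

By integrality, $g=0$ and $\min(a_0,a_1)=0$. Using $x$ in Lemma 4 strengthens the first inequality of (3) to $a_1+b_0\le k-1$. Hence $a_1=0$ and $a_0=k$. It follows that $b_1=0$ and $b_0\le k-1$. This contradicts (4), since $\psi(k)-\psi(k-1)\ge1$.

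**Case 2: $d(\ell)>\ell/(16L)$.** Put $h=\lfloor d(\ell)/2\rfloor$. Since $d(\ell)>50$,
$$h\ge25,\qquad h>\frac{\ell}{48L},\qquad\mu<\frac h{100}.$$
Choose disjoint sets $Q_0,Q_1$ of $h$ points each, such that every pattern on $Q_0\cup Q_1$ is taken by an $\ell$-large set.

Let $U$ be the set of hypotheses equal to 0 on $Q_0$ and to 1 on $Q_1$. Define $\nu$ by choosing a uniform pattern on $Q_0\cup Q_1$ and then a uniform hypothesis with that pattern. Claim 2 applies to $U$ and $\nu$. By Claim 3, some $B\in\mathcal B$ has $\nu(B)\ge2^{-10\mu-2}$.

Under $\nu$, the pattern on each $Q_i$ is uniform. So the number of patterns that $B$ takes on $Q_i$ is at least
$$2^{h-10\mu-2}>2^{0.82h}\ge\sum_{r\le h/4}\binom hr.$$
The last inequality holds because the binary entropy of $1/4$ is less than $0.82$. By Sauer–Shelah, $B$ shatters more than $h/4$ points of each $Q_i$. Thus
$$\operatorname{ch}(Q_0,B)>5\mu,\qquad\operatorname{ch}(Q_1,B)>5\mu.$$

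On the other hand, $\max(a_0,a_1)\ge k-g-4\mu\ge k-5\mu$. If $a_1$ is the maximum, place the corresponding subchain of $\mathcal A$ before a longest chain in $(Q_0,B)$. If $a_0$ is the maximum, place its subchain after a longest chain in $(Q_1,B)$. Lemma 4 applies in either case, because the hypotheses of $\mathcal A$ lie in $U$. We obtain a chain of length greater than $k$, a contradiction.

Therefore $K\le20000L$, which proves Theorem 7. ∎

## 4. A linear bound is false

In this section and Section 6, $X=\{0,1\}^{<t}$ and $Y=\{0,1\}^t$. The *level* of $x$ is its length $|x|$.

We use the following observation twice. Suppose $y_0,x_1,y_1,\dots,x_n,y_n$ satisfies $x_p0\preceq y_q$ exactly when $q<p$. Put $i_q=|y_q\wedge y_0|$. Since $x_p0\preceq y_0$, we have $x_p0\preceq y_q$ exactly when $i_q>|x_p|$. Hence
$$|x_1|\ge i_1>|x_2|\ge i_2>\dots>|x_n|\ge i_n.\tag{5}$$

### Construction

Let $t=W^2$ be large. Put $s=\lceil\sqrt{\log t}\rceil$ and $\varepsilon=1/\log t$. Divide the levels into $W$ *windows* of $W$ consecutive levels. For each level $i$ and window $w$, choose an $s$-element set $S_{i,w}\subseteq w$ so that the following holds.

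> $(\ast)$ For any sets $I,J$ of at least $\varepsilon t$ levels each, there are $i\in I$ and a window $w$ with $S_{i,w}\subseteq J$.

Independent uniform choices work. Indeed, $J$ has at least $\varepsilon W/2$ elements in each of at least $\varepsilon W/2$ windows. For such a window,
$$\Pr[S_{i,w}\subseteq J]\ge(\varepsilon/4)^s=t^{-o(1)}.$$
So a given pair $I,J$ fails with probability at most $\exp(-t^{3/2-o(1)})$, and there are at most $4^t$ pairs.

For a point $x$, let $\bar x$ be its prefix at the first level of its window. A *patch* is the set of all points with a given $\bar x$, which we call its root.

For each hypothesis $y$ and each patch whose root $\tau$ is not a prefix of $y$, choose independently a uniform level
$$\xi(y,\tau)\in S_{|y\wedge\tau|,w},$$
where $w$ is the window of the patch. Set $E(x,y)=0$ in the following two cases, and $E(x,y)=1$ otherwise:

- $x0\preceq y$ (a *tree zero*);
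- $\bar x\not\preceq y$ and $|x|=\xi(y,\bar x)$ (a *random zero*).

This relation has a $t$-tree. The next two facts hold for every outcome of $\xi$.

**Fact A.** A chain whose points lie on one branch has length at most $4\varepsilon t$.

*Proof.* Suppose $x_p,x_{p'}$ lie in one window and $p<p'$. They then lie in one patch, at different levels. A chain hypothesis with a random zero at $x_p$ would also have a zero at $x_{p'}$, which is impossible. So after deleting the point of largest index in each window, we have a subchain with only tree zeros. It satisfies (5).

Suppose its length is $n\ge3\varepsilon t$, and put $m=\lfloor n/2\rfloor$. Let $I=\{i_q:q>m\}$. Let $J$ be $\{|x_p|:p\le m\}$ with the window containing $i_{m+1}$ removed. Both sets have at least $\varepsilon t$ elements.

By $(\ast)$, $S_{i_q,w}\subseteq J$ for some $q>m$ and some window $w$. This window starts after level $i_q$. If $\tau$ is the root of its patch on the branch $y_0$, then $\tau\not\preceq y_q$ and $|y_q\wedge\tau|=i_q$. Thus $\xi(y_q,\tau)\in J$, so $y_q$ has a random zero on the subchain. This is a contradiction.

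The original length was therefore at most $3\varepsilon t+W\le4\varepsilon t$. ∎

**Fact B.** In any chain, a hypothesis has random zeros at no more than two chain points of any one patch.

*Proof.* Three such points $x_p,x_{p'},x_{p''}$, with $p<p'<p''$, would have the same level. Since $E(x_p,y_p)=1$, the hypothesis $y_p$ has no random zero at that level of the patch. It must therefore have tree zeros at both $x_{p'}$ and $x_{p''}$. This is impossible for distinct points of one level. ∎

Now put $k=\lceil20t/\log s\rceil=\Theta(t/\log\log t)$. A chain of length $k$ has $k(k+1)/2$ zeros. By Fact A, at most $4\varepsilon t(k+1)=o(k^2)$ of them are tree zeros. By Fact B, the others prescribe the values of at least $k^2/5$ distinct variables $\xi(y,\tau)$.

A fixed sequence is therefore a chain of length $k$ with probability at most $s^{-k^2/5}\le2^{-4tk}$. There are at most $2^{t(2k+1)}$ sequences, so some outcome has no such chain. Its threshold dimension is at most $k$, and hence $H(k)\ge t$.

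This holds for every large square $t$. Since $H$ is nondecreasing, $H(k)=\Omega(k\log\log k)$. This completes the proof of Theorem 1. ∎

## 5. The upper bound for real-valued functions

We prove Theorem 3(b). The tail iteration at the end is in the spirit of Rudelson and Vershynin [RV]. The one-step extension used for (8) goes back to Hodges; see also [CT, HL].

Let $R=6j$ and $k\ge2$. Suppose $f$ has a $(t,(R-1)\delta)$-tree but no $(k,\delta)$-ladder. Use the nodes of this tree as points and its leaves as hypotheses. With $\phi=(f(x_\sigma,y_\eta)-r_\sigma)/\delta$, define
$$G(\sigma,\eta)=\begin{cases}0&\text{if }\phi\le0,\\ \lceil\phi\rceil&\text{if }0<\phi<R-1,\\ R&\text{if }\phi\ge R-1.\end{cases}$$

For an integer $0\le a\le R-2$, define an *$a$-chain* like a chain, reading "$G\le a$" for 0 and "$G\ge a+2$" for 1. An $a$-chain of length $k$ gives a $(k,\delta)$-ladder with values $r_\sigma+a\delta$. So all $a$-chains have length less than $k$.

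Decision trees now branch on $G=0$ and $G=R$. A hypothesis that meets an intermediate value reaches no leaf. With these conventions, Lemmas 4 and 5 hold with the same proofs.

We use the disambiguation theorem of Alon, Hanneke, Holzman and Moran [AHHM]. It states that a class of partial binary functions on $n\ge2$ points, of VC dimension at most $k$, admits a family of $n^{O(k\log n)}$ total functions containing an extension of each member.

For each $a$, apply this theorem to the partial functions given by $G\le a$ and $G\ge a+2$. Their VC dimension is less than $k$. Group hypotheses that receive the same extension for every $a$. Put $s=4Rk$. We conclude that, for any set of at most $32st^2$ points, the hypotheses can be partitioned into at most $N$ cells so that each of these points varies by at most 1 on each cell, where
$$\log N=O_j(k\log^2(kt)).$$

Put $\Lambda=\log(16tN)$ and $\gamma=(\log2k)^{-1/j}$. For a restriction $(X,Y)$ of $G$ with $Y\ne\emptyset$, let $L_a$ be its greatest $a$-chain length. Put $\Sigma=\sum_aL_a$ and $\Pi=\prod_aL_a$. We claim that
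$$\log\pi_t(X,Y)\le\Lambda\,\Sigma\,\Pi^{1/\gamma}.\tag{6}$$
For the whole tree, (6) gives $t\le\Lambda Rk^{1+R/\gamma}$. Hence $\log t=O_j((\log k)^{1+1/j})$, as required.

We prove (6) by induction on $\Sigma$. Suppose it fails for $(X,Y)$. Then $\pi_t\ge2$, so every $L_a\ge1$. Put $F=\Lambda(\Sigma-1)\Pi^{1/\gamma}>0$. By induction, a further restriction $(X',Y')$ with $L'_a<L_a$ satisfies
$$\log\pi_t(X',Y')\le F\,(L'_a/L_a)^{1/\gamma}.\tag{7}$$
Keep the numbers $L_a$ fixed, replace $Y$ by a largest separated subset, and fix its separating tree. Then $\log|Y|>F+\Lambda$.

### Two decoupled sets

Write $y\sim_zy'$ if $|G(x,y)-G(x,y')|\le1$ for all $x\in P(z)$. Apply Lemma 6 with the uniform measure and $\varepsilon=1/(16s)$, and then apply the partition bound to the sampled paths. This partitions $Y$ into at most $N$ cells. Two members of one cell satisfy $y\sim_zy'$ for all but an $\varepsilon$-fraction of $z\in Y$.

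Choose $y_*,z_*\in Y$ independently and uniformly, and let $C,C'$ be their cells. Call $(y,z)\in C\times C'$ *bad* if $y\not\sim_zy_*$ or $z\not\sim_yz_*$.

For a uniform pair in $C\times C'$, the element $z$ is uniform on $Y$ and independent of $(y,y_*)$, and symmetrically. So the expected fraction of bad pairs is at most $2\varepsilon$. Each of $C,C'$ has size less than $|Y|/(4N)$ with probability less than $1/4$. We can therefore fix an outcome in which both cells have size at least $|Y|/(4N)$ and the bad fraction is at most $4\varepsilon=1/(4s)$.

Let $A$ consist of the members of $C$ with at most $|C'|/(2s)$ bad partners. Then $|A|\ge|C|/2$. Define
$$X_A^{\le v}=\{x\in P(A):G(x,z_*)\le v\},$$
and define $X_A^{\ge v}$ similarly.

For each $1\le v\le R-5$, fix longest $(v+1)$-chains in $(X_A^{\le v},A)$ and in $(X_A^{\ge v+4},A)$. Choose $S\subseteq A$ with $|S|\le s$ so that all these chains have their hypotheses in $S$ and their points in $P(S)$.

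Let $B$ consist of the members of $C'$ with no bad partner in $S$. Then $|B|\ge|C'|/2$. Define $X_B^{\le v}$ and $X_B^{\ge v}$ in the same way, using $P(B)$ and $y_*$. Both $\log|A|$ and $\log|B|$ are at least $F+\log(2t)$.

For $D\in\{A,B\}$, put
$$u_D(v)=\frac{\log\pi_t(X_D^{\le v},D)}F,\qquad w_D(v)=\frac{\log\pi_t(X_D^{\ge v},D)}F.$$
Lemma 5(b) gives $u_D(v)+w_D(v+1)\ge1+\log(2t)/F$.

### The extreme values

We show that
$$u_D(1)\ge1/k,\qquad w_D(R-1)\ge1/k.\tag{8}$$
By symmetry it suffices to treat $u_A(1)$. For this it is enough to show that $w_A(2)\le1-1/k+\log(2t)/F$, which is clear if $w_A(2)=0$.

Otherwise, apply Lemma 5(a) to a largest subset of $A$ separated using $X_A^{\ge2}$. We get a point $x\in X_A^{\ge2}$ and a subset $A'$ of that set on which $G(x,\cdot)=0$, with
$$\log|A'|\ge Fw_A(2)-\log(2t).$$
Any 0-chain in $(X_A^{\ge2},A')$ can be extended by appending $x,z_*$. Its length is thus at most $L_0-1$. Now (7) gives $\log|A'|\le F(1-1/k)$, which proves (8).

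### The intermediate values

Let $1\le v\le R-5$ and $\{D,D'\}=\{A,B\}$. Take longest $(v+1)$-chains in $(X_D^{\ge v+4},D)$ and $(X_{D'}^{\le v},D')$, using the previously fixed chain on the side of $A$. Both have positive length by (8).

No pair in $S\times B$ is bad. So the points of the first chain have values at least $v+3$ on the hypotheses of the second. The points of the second have values at most $v+1$ on the hypotheses of the first. By Lemma 4, the two lengths sum to at most $L_{v+1}$. Applying (7) to both restrictions gives
$$w_D(v+4)^\gamma+u_{D'}(v)^\gamma\le1.\tag{9}$$

Since $\gamma\le1$, it follows that
$$u_D(v+3)\ge1-w_D(v+4)\ge u_{D'}(v)^\gamma,$$
$$w_{D'}(v+1)\ge1-u_{D'}(v)\ge w_D(v+4)^\gamma.$$
Starting from (8), iterate each inequality $j-1$ times. For both choices of $D$ we get
$$u_D(3j-2)\ge k^{-\gamma^{j-1}},\qquad w_D(3j+2)\ge k^{-\gamma^{j-1}}.$$
Then (9) with $v=3j-2$ gives $2k^{-\gamma^j}\le1$. This is false, because $\gamma^j=1/\log(2k)$. So (6) holds, and Theorem 3(b) follows. ∎

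## 6. Lower bounds for real-valued functions

Let $g$ be a matrix indexed by $\{0,\dots,w-1\}^2$, with entries in $\{1,\dots,R-1\}$. We define a function $G_m$ on the tree of height $w^m$.

Set $G_m(x,y)=0$ if $x0\preceq y$, and $G_m(x,y)=R$ if $x1\preceq y$. Otherwise $|x\wedge y|<|x|$. Write these two numbers with $m$ digits in base $w$. Let $u,v$ be their respective digits at the most significant position where they differ, and set $G_m(x,y)=g(u,v)$.

The function $G_m/R$ has a $(w^m,1)$-tree. Suppose $\rho<R$ and it has a $(k,1/\rho)$-ladder. For $p\ge2$, put $a_p=\max_{q<p}G_m(x_p,y_q)$. By integrality, $G_m(x_p,y_q)\ge a_p+2$ for all $q\ge p$. By the pigeonhole principle,
$$G_m\text{ has an }a\text{-chain of length at least }\frac{k-1}{R-1}\text{ for some }0\le a\le R-2.\tag{10}$$

### Proof of Theorem 3(a)

The upper bound is from [CT]. For the lower bound, take $R=3$, $m=1$ and $w=t\ge2$. Put $r=\lceil2\log t\rceil+1$. Since $2t^{2r}2^{-r^2}<1$, some $\{1,2\}$-matrix $g$ has no constant $r\times r$ submatrix.

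A 0-chain of length $n$ satisfies (5). Moreover $g(i_q,|x_p|)=2$ whenever $p<q$. This gives a constant square submatrix of order $\lfloor n/2\rfloor$, so $n<2r$. The same bound holds for 1-chains by symmetry.

By (10), every $(k,1/\rho)$-ladder has $k=O(\log t)$. Hence $T_\rho(k)=2^{\Omega(k)}$. ∎

### Proof of Theorem 3(c)

Take $R=2j+2$, a large integer $h$, and $w=2^{h^{j+2}}$. Choose the entries of $g$ independently. For $1\le i\le j$, each of the values $j+1\pm i$ has probability $2^{-h^{i+1}}$. The value $j+1$ has the remaining probability, which is at least $1/2$.

Consider $a$ with $a+1=j+1-i$, where $0\le i\le j$. The other values of $a$ are symmetric. An entry equals $a+1$ with probability at least $2^{-h^{i+1}}$. It is at most $a$ with probability at most $2^{-h^{i+2}/2}$. Put
$$r=6h^{j-i},\qquad s=2^{2h^{i+1}}\ge r.$$
For large $h$, union bounds show that the following properties fail with probability at most $w^{-r}$ and $w^{-s}$ respectively:

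- (i) no $r\times r$ submatrix has all entries at most $a$;
- (ii) every $s\times s$ submatrix contains the entry $a+1$.

Fix $g$ satisfying these properties, and their symmetric versions, for all $a$. Let $\lambda_m$ be the greatest $a$-chain length in $G_m$, so $\lambda_0=1$. We show that
$$\lambda_m\le s^{r+2}\lambda_{m-1}+2w^2.\tag{11}$$

**Decomposing a chain.** Divide the levels into $w$ blocks of length $b=w^{m-1}$, numbered by their leading digit. Take an $a$-chain of positive length. Let $\tau$ be the longest common prefix of its hypotheses whose length is a multiple of $b$. Write $|\tau|=ub$, and call $u$ the *label* of the chain.

Every point of the chain extends $\tau$, since any other point is constant on its hypotheses. Call the points in block $u$ *local*. They give an $a$-chain in a copy of $G_{m-1}$, so there are at most $\lambda_{m-1}$ of them.

Any other point $x$ lies in a block $v>u$. Let $\tau_x$ be its prefix of length $(u+1)b$. Then $x$ has value $g(u,v)$ on every chain hypothesis not extending $\tau_x$, and there is at least one such hypothesis. So either $g(u,v)\le a$, in which case we call $x$ *low*, or $g(u,v)\ge a+2$, in which case we call it *high*.

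All hypotheses after a low point $x$ extend $\tau_x$. So the low points other than the first form a chain whose hypotheses share a prefix of length $(u+1)b$. Similarly, all hypotheses before a high point $x$ extend $\tau_x$, so the same holds for the high points other than the last. Call these two chains the low and high *children*, omitting any child of length zero.

Repeating this produces a binary tree $\mathcal T$ of chains, with labels strictly increasing along branches. Each vertex passes all its points to its children, except for its local points and at most two others.

Incomparable vertices of $\mathcal T$ have no points in a common block. Indeed, at their last common ancestor that block would be both low and high. Thus $\mathcal T$ has at most $w$ leaves and at most $w^2$ vertices.

**Counting local points.** Call a vertex *productive* if it has a local point. By the preceding observations, productive vertices have distinct labels.

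Consider a vertex whose subtree contains at least $s$ productive vertices. Use their labels as columns of $g$, and the labels of the proper ancestors of the vertex as rows. This submatrix avoids $a+1$. By (ii), the vertex has fewer than $s$ proper ancestors. By (i), the path to it enters a low child fewer than $r$ times.

There are at most $s^r$ such paths, hence at most $s^r$ such vertices. Removing them leaves at most $s^r+1$ subtrees, each with fewer than $s$ productive vertices. So there are at most $s^{r+2}$ productive vertices in total. This proves (11).

Finally, $s^{r+2}\le2^{16h^{j+1}}=w^{16/h}$, so (11) gives $\lambda_h\le3w^{18}$. By (10), for large $h$ the function $G_h/R$ has no $(w^{19},1/\rho)$-ladder. Therefore
$$\log T_\rho\big(2^{19h^{j+2}}\big)\ge h^{j+3}.$$
Since $T_\rho$ is nondecreasing, Theorem 3(c) follows. ∎

## 7. What remains open

Theorem 1 determines $H(k)$ only up to logarithmic factors. For functions, we do not know whether $T_\rho$ is subexponential when $3\le\rho<5$. Conant and Terry ask whether $T_2(k)=O(2^k)$. Theorem 3(a) shows that exponential growth is unavoidable there, but it does not determine the base.
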